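\documentclass[fleqn,12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\f}{\boldsymbol{f}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\let\sub=\subseteq
\let\bs=\setminus
\let\w=\omega
\let\e=\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{proof}{\medskip\noindent{\bf Proof: }}{\hfill$\Box$\medskip}

\title{A polynomial theorem of the complement\\ for sub-Pfaffian and exponential sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the complement of a restricted sub-Pfaffian set of degree $D$ is defined by an existential formula whose number of variables does not depend on $D$, and whose degree is polynomial in $D$. The same holds for connected components and for the cells of a cylindrical decomposition. These statements remain true when the unrestricted exponential is adjoined, which gives a polynomial form of Wilkie's model completeness theorem.

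The main tool is a partition theorem. A semi-algebraic set of degree $D$ can be cut into polynomially many semi-algebraic pieces, each of which meets the graph of a Pfaffian chain in a number of connected components bounded independently of $D$.
\end{abstract}

\section*{Introduction}

\subsection*{Origins of the problem}

A sequence $\f=(f_1,\ldots,f_\ell)$ of analytic functions on an open box $G$ is a {\bf Pfaffian chain} of degree $\alpha$ when
\begin{equation}\label{eq:chain}
df_i=\sum_j P_{i,j}(x,f_1(x),\ldots,f_i(x))\,dx_j,\qquad 1\le i\le\ell,
\end{equation}
for polynomials $P_{i,j}$ of degree at most $\alpha$. Sign conditions on polynomials in $(x,\f(x))$ define the {\bf semi-Pfaffian} sets, and their projections are called {\bf sub-Pfaffian}. Khovanskii's estimates~\cite{kh} involve two kinds of parameters. They are polynomial in the degrees, and exponential in the number of variables and the length of the chain. A construction will therefore preserve polynomial bounds if the number of variables it introduces is independent of the degrees.

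The known constructions of the complement do not have this property. The complement of a restricted sub-Pfaffian set is sub-Pfaffian~\cite{ga96,wi96}, and Gabrielov and Vorobjov~\cite{gv01} made this effective. But to single out one point in a fiber with $N$ points, these proofs quantify over all $N$ points, and $N$ grows with the degree. For polynomials, Thom's lemma avoids this, by distinguishing roots through the signs of the derivatives. No substitute has been available for Pfaffian functions.

Two ways around the obstacle have been found. Zell's thesis~\cite[Chapter~3]{zell} bounds the Betti numbers of sets defined with alternating quantifiers without describing any complement, by Alexander duality and a spectral sequence (see~\cite{mv} for recent progress). Binyamini and Vorobjov~\cite{bv} obtained a polynomial cell decomposition by changing the measure of complexity: in their {\bf $*$-format}, a connected component of a semi-Pfaffian set is counted as no more complicated than the set itself. In terms of actual formulas, the known format of such a component still grows with the degree~\cite[Remark~10]{bv}. Binyamini, Novikov and Zak~\cite[Section~1]{bnz} identify the corresponding growth for complements as the central difficulty with the ordinary format. The purpose of this paper is to remove it.

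\subsection*{Overview of the results}

Let $I=[0,1]$ and $D\ge2$. Fix a Pfaffian chain $\f$ of length $\ell\ge0$ and degree at most $D$, on an open box containing $I^\nu$. A semi-algebraic set {\em has degree} $D$ if it is a Boolean combination of sign conditions on polynomials whose degrees add up to at most $D$.

\begin{definition}[Width and degree]\label{df:width}
A set $Y\sub\R^n$ has {\em width} $m$ and {\em degree} $D$ if there is a semi-algebraic set $X$ of degree $D$ such that
\begin{multline}\label{eq:Y}
Y=\{x\mid \exists u_1,\ldots,u_m\in I^\nu,\ \exists z\in\R^m,\\
(x,u,z,\f(u_1),\ldots,\f(u_m),e^{z_1},\ldots,e^{z_m})\in X\}.
\end{multline}
The description is {\em restricted} if $z$ and its exponentials are absent.
\end{definition}

\begin{theorem}[Cell decomposition]\label{th:main}
For all $n,m,\nu,\ell$ there is an integer $c$ with the following property. Any family of at most $D$ subsets of $\R^n$, of width $m$ and degree $D$, admits a compatible cylindrical cell decomposition with at most $D^c$ cells, each of width $c$ and degree $D^c$ in the same chain $\f$. If the given descriptions are restricted, so are those of the cells.
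\end{theorem}

\begin{corollary}[Theorem of the complement]\label{cor:main}
The following hold, both in the restricted and in the general setting.
\begin{enumerate}
\item The complement and the connected components of a subset of $\R^n$ of width $m$ and degree $D$ have width $c$ and degree $D^c$, where $c=c(n,m,\nu,\ell)$.
\item Consider a prenex formula with $r$ variables, whose atoms are relations $y=f_i(x)$ (with $x\in I^\nu$), relations $y=e^x$, and sign conditions on polynomials whose degrees add up to at most $D$. The set it defines has width $c$ and degree $D^c$, where $c=c(r,\nu,\ell)$.
\end{enumerate}
Moreover, a restricted sub-Pfaffian set of $*$-format $F$ and $*$-degree $D$ has an ordinary format bounded in terms of $F$, and an ordinary degree polynomial in $D$. Thus the filtrations $\Omega$ and $\Omega^*$ of~\cite{bnz} are equivalent.
\end{corollary}

For $\ell=0$, part~2 is Wilkie's theorem~\cite{wi96} on the real exponential field, with a number of quantifiers independent of the degrees. The replacement for Thom's lemma is Theorem~\ref{th:part}, which holds for unrestricted chains and says in particular the following.

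\begin{quote}\itshape
A semi-algebraic set of degree $D$ has a partition into polynomially many semi-algebraic sets of polynomial degree, such that each piece meets the graph of $\f$, in every fiber of a given coordinate projection, in a number of connected components bounded independently of $D$.
\end{quote}

Section~1 collects the results we quote. The partition theorem is proved in Sections~2 and~3. Section~4 deals with restricted sets, and Section~5 with the exponential.

\subsection*{Some general remarks about the results}

The new ingredients are the partition theorem and the polynomial bound on exponents in Section~5. The rest follows established patterns. Lemma~\ref{lem:rolle} is a form of Khovanskii's Rolle argument, and partitions adapted to Pfaffian forms go back to Moussu and Roche~\cite{mr}. The passage from boundaries to cells follows~\cite{ga96,wi99,gv01}. Lowering the number of unbounded exponentials by comparing rates of growth is Wilkie's idea~\cite{wi96}.

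Polynomial bounds in the presence of the exponential have recently been obtained by Binyamini, Carmon and Novikov~\cite{bcn}, using complex cells. They measure complexity in the filtration of an underlying sharply o-minimal structure. What Theorem~\ref{th:main} adds to~\cite{bv,bcn} is the description of the cells by existential formulas of bounded width in the original functions.

The constants $c$ are very large. We do not improve the dependence on the number of variables in the Betti number bounds of~\cite{zell}, nor the factor $2^{\ell(\ell-1)/2}$ in Khovanskii's theorem. We prove no theorem of the complement for arbitrary unrestricted chains.

\section{Preliminaries}

This section fixes the terminology, states the results used without proof, and gives the version of Rolle's theorem that we need.

\subsection{Conventions and known results}

A quantity is {\bf bounded} if it has an upper bound depending only on the numbers of variables, the widths, the lengths of chains, and the integers $B$ and $e$ below. It is {\bf polynomial} if it is at most $D^c$ with $c$ bounded. These bounds never depend on the values of real coefficients. The degree of a map is that of its graph. The fiber of $X$ over $x$ is $X_x$, and the frontier of $X$ is $\partial X=\overline X\bs X$. A {\em Nash} map is an analytic semi-algebraic map.

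\medskip\noindent{\bf (S) Semi-algebraic sets}~\cite{bpr}. In a bounded number of variables, a prenex formula in polynomially many sets of polynomial degree defines a set of polynomial degree. Such a family has a compatible cylindrical decomposition with polynomially many cells of polynomial degree. We close the family of polynomials under $\partial/\partial x_i$ before eliminating $x_i$. Then each section is a simple root, at all its points, of one polynomial. Hence the sections are Nash, and each cell is {\em effectively non-singular}: it is open in a set $\{F_1=\cdots=F_r=0,\ dF_1\wedge\cdots\wedge dF_r\ne0\}$, with $F_i$ of polynomial degree.

\medskip\noindent{\bf (G1) Frontier}~\cite{ga98}. The closure and the frontier in $G$ of a semi-Pfaffian set are semi-Pfaffian in the same chain. The number and the degrees of the functions describing them are polynomial in those of the original description and in the degree of the chain.

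\medskip\noindent{\bf (G2) Multiplicity}~\cite{ga95}. Let $F_1,\ldots,F_N$ be Pfaffian functions of polynomial degree in a common chain of polynomial degree, holomorphic near $v\in\C^N$. The number of isolated solutions of $F_1=\cdots=F_{N-1}=F_N-\e=0$ that converge to $v$ as $\e\to0$ is polynomial. The point $v$ need not be an isolated solution for $\e=0$.

\medskip\noindent{\bf (O) O-minimality}~\cite{vdd,vddm}. All our sets are definable in the o-minimal structure $\R_{\rm an,exp}$. The restricted ones are globally subanalytic, so restricted functions of one variable have Puiseux expansions. We use dimension theory and curve selection freely. We also use the following fact~\cite[Chapter~6, \S2]{vdd}: a bounded definable map $(b,\e)\mapsto u(b,\e)$ that is continuous in $\e$ is jointly continuous, once $b$ is restricted to the complement of a closed nowhere dense set.

\subsection{A Rolle lemma}

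\begin{lemma}[Rolle step]\label{lem:rolle}
Let $M$ be an analytic manifold of dimension $K+1$, with analytic functions $H=(H_1,\ldots,H_K)$, $h$, $t$, $J$ and $\rho\ge0$. Let $\w$ be an analytic $1$-form that equals $dh$ at each zero of $h$. Assume that $J$ vanishes exactly where $dH_1\wedge\cdots\wedge dH_K\wedge\w$ does, and that $\{\rho\le R,\ a\le t\le b\}$ is compact for all $R$. Put
\[
\Cc=\{H=0,\ J\ne0\},\qquad \Phi=\rho+J^{-2}.
\]
Let $P$ be a finite set of zeros of $h$ on $\Cc\cap\{a<t<b\}$, and let $R>\max_P\Phi$. Then $\Cc$ has at least $|P|$ points in
\[
\{\Phi=R,\ a\le t\le b\}\cup\{t=a\}\cup\{t=b\}.
\]
\end{lemma}

\begin{proof}
The set $\Cc$ is a smooth curve, oriented by $\w$. For this orientation, $h$ has a positive derivative at each of its zeros. So a component of $\Cc$ that contains a zero of $h$ contains only one, and it is not a circle.

The set $\Cc\cap\{\Phi\le R,\ a\le t\le b\}$ is compact, since $\Phi\le R$ forces $\rho\le R$ and $J^2\ge1/R$. Its component through a point of $P$ is thus a compact arc. The endpoints of this arc lie in the set of the statement, and distinct points of $P$ give disjoint arcs.
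\end{proof}

\begin{rem}\label{rem:sard}
By Sard's lemma, almost every $R$ is a regular value of $\Phi|_{\Cc}$. The points of $\Cc\cap\{\Phi=R\}$ are then non-degenerate zeros of $(H,\ g\,(J^2(\rho-R)+1))$, for any positive analytic $g$. Similarly, for almost every $a$, the points of $\Cc\cap\{t=a\}$ are non-degenerate zeros of $(H,t-a)$.
\end{rem}

\section{Systems of bounded degree in a Nash map}

In this section, we cut the domain of a Nash map $A$ of high degree into pieces on which every system of low degree in $A$ has few solutions. The difficulty is that the walls of the pieces have high degree themselves, and take part in any Rolle argument. We therefore include in the statement an exhausting function for each piece, together with its derivatives.

\begin{definition}[$B$-functions]
Let $U\sub\R^p\times\R^d$ be open, with coordinates $(x,z)$. Let $A:U\to\R^r$ and $g:U\to\R$ be analytic, and fix $x$ and $k\le B$. A {\em $B$-function} of $(A,g)$ is a function of $(z,w)\in U_x\times\R^k$ given by a real polynomial of degree at most $B$ in $z$, in $w$, and in the partial derivatives of $A$ and $g$ of orders $0,\ldots,B$ at $(x,z)$. Derivatives with respect to $x$ are allowed.
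\end{definition}

\begin{proposition}[Uniform cutting]\label{prop:cut}
Let $\Omega\sub\R^p\times(0,1)^d$ be open and semi-algebraic, and let $A:\Omega\to\R^r$ be a Nash map of polynomial degree. For any $B$, there are polynomially many disjoint open sets $U\sub\Omega$ with dense union, each equipped with an open set $W\sub\R^p$ and a Nash function $g:U\to(0,1]$. All of them are semi-algebraic of polynomial degree, and the following hold.
\begin{enumerate}
\item $(x,z)\mapsto(x,g(x,z))$ is a proper map from $U$ to $W\times(0,1]$.
\item For every $x$ and $k\le B$, any system of $d+k$ $B$-functions of $(A,g)$ has at most $C$ non-degenerate zeros in $U_x\times\R^k$, where $C=C(p,d,r,B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $d$, for all $p$ and $B$ at once. For $d=0$, take $U=W=\Omega$ and $g=1$, and apply B\'ezout's inequality. For $d>0$, write the fiber coordinates as $(t,z)\in(0,1)\times(0,1)^{d-1}$.

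\medskip\noindent{\bf Step one:} {\em freeing the coefficients.}
Fix $k\le B$. Let $H^0$ be the general system of $d+k$ polynomials of degree $3B$ in $t,z,w$ and the derivatives of $A$ and $g$ up to order $B$. Its coefficients are indeterminates $c_1,\ldots,c_N$, and for now $A$ and $g$ are only symbols. We define square systems $H^j$, for $1\le j\le N$, with unknowns $(t,z,w,c_1,\ldots,c_j)$ and parameters $c_{j+1},\ldots,c_N,R_1,\ldots,R_j$. Let $J_j$ be the Jacobian determinant of $H^{j-1}$ with respect to its unknowns, and put
\[
\rho_j=\frac1g+|w|^2+c_1^2+\cdots+c_j^2,\qquad
H^j=\bigl(H^{j-1},\ g\,(J_j^2(\rho_j-R_j)+1)\bigr).
\]
These are differential polynomials that depend only on $p,d,r,B,k$. Let $B'$ bound their degrees, their orders and $k+N$, for all $k\le B$.

Apply the induction hypothesis to $A$, with base coordinates $(x,t)$ and with $B'$ in place of $B$. Let $C'$ be the resulting constant. It is enough to subdivide each of the resulting pieces $(U',W',g)$. We may assume that $W'\sub\R^p\times(0,1)$.

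\medskip\noindent{\bf Step two:} {\em the special values of $t$.}
Let $\Sigma_N(x,R_1,\ldots,R_N)$ be the set of $t$-coordinates of the non-degenerate zeros of $H^N$ with $(x,t,z)\in U'$. It is finite, because these zeros form a discrete semi-algebraic set. For $j=N,\ldots,1$, let $\Sigma_{j-1}(x,R_1,\ldots,R_{j-1})$ be the set of limits of sequences
\[
t_i\in\Sigma_j(x,R_1,\ldots,R_{j-1},R^{(i)}),\qquad R^{(i)}\to+\infty.
\]
This set is again finite. Indeed, a semi-algebraic subset of the $(R,t)$-plane with finite fibers is, for large $R$, a finite union of graphs of monotone functions. By (S), each $\Sigma_j$ is a semi-algebraic family of polynomial degree. Note that it does not involve the coefficients $c_i$.

\medskip\noindent{\bf Step three:} {\em counting between special values.}
We claim the following, for all values of $x$ and of the parameters. If $T\sub W'_x$ is an open interval disjoint from $\Sigma_j(x,R_1,\ldots,R_j)$, then $H^j$ has at most $2(N-j)C'$ non-degenerate zeros with $t\in T$.

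For $j=N$, this is the definition of $\Sigma_N$. Assume the claim for $j$. Let $T$ be disjoint from $\Sigma_{j-1}$, and let $P$ be a finite set of non-degenerate zeros of $H^{j-1}$ with $t\in T$, for the value $c_j=\gamma$. We apply Lemma~\ref{lem:rolle} to
\[
M=\{(t,z,w,c_1,\ldots,c_j)\mid (x,t,z)\in U',\ t\in T\},
\]
with $H=H^{j-1}$, $h=c_j-\gamma$, $\w=dc_j$, $J=J_j$ and $\rho=\rho_j$. Choose $a'<a<b<b'$ in $T$, such that $t(P)\sub(a,b)$ and $a,b$ are regular values of $t|_{\Cc}$. The compactness hypothesis follows from property~1 for $U'$.

By the definition of $\Sigma_{j-1}$, the interval $[a',b']$ misses $\Sigma_j$ for all large $R_j$. Choose such an $R_j>\max_P\Phi$ that is a regular value of $\Phi|_{\Cc}$. By Remark~\ref{rem:sard} and the claim for $j$, at most $2(N-j)C'$ points of $\Cc$ satisfy $\Phi=R_j$ and $a\le t\le b$.

The points of $\Cc\cap\{t=a\}$ are non-degenerate zeros of $H^{j-1}|_{t=a}$, in the unknowns $(z,w,c_1,\ldots,c_j)$. This is a square system of $B'$-functions on $U'_{(x,a)}\times\R^{k+j}$, so there are at most $C'$ such points. The same holds for $t=b$. Hence $|P|\le2(N-j)C'+2C'$, which proves the claim.

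\medskip\noindent{\bf Step four:} {\em cutting.}
Decompose $\R^{p+1}$ compatibly with $W'$ and with the sets $\Sigma_0$ for all $k\le B$. The open cells contained in $W'$ are disjoint from these sets, and have the form
\[
\{(x,t)\mid x\in W,\ \theta^-(x)<t<\theta^+(x)\},
\]
with $\theta^\pm$ Nash. Let $U$ be the part of $U'$ above such a cell, and put
\[
\tilde g=g\cdot(t-\theta^-(x))(\theta^+(x)-t).
\]
The union of these sets $U$ is dense in $U'$. If $x$ stays in a compact subset of $W$ and $\tilde g\ge\e$, then $(x,t)$ stays in a compact subset of the cell and $g\ge\e$. This gives property~1 for $(U,W,\tilde g)$.

For fixed $x$, all derivatives of $\theta^\pm$ are constants. So each derivative of $\tilde g$ is a polynomial of degree at most $3$ in $t$ and in derivatives of $g$ of no higher order. Every system of $B$-functions of $(A,\tilde g)$ is therefore an instance of $H^0$. Property~2 is now the case $j=0$ of Step three.
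\end{proof}

\section{The partition theorem}

We now apply Proposition~\ref{prop:cut} to Pfaffian forms. Consider any chain~\eqref{eq:chain} of polynomial degree on an open box $G\sub\R^n$, possibly unbounded. Let $\Gamma\sub G\times\R^\ell$ be its graph, and let
\[
\w_i=dy_i-\sum_jP_{i,j}(x_1,\ldots,x_n,y_1,\ldots,y_i)\,dx_j.
\]
Fix $p\le n$. Fibers are taken over the first $p$ coordinates, which are denoted by $x$.

\begin{theorem}[Partition]\label{th:part}
Let $X\sub G\times\R^\ell$ be semi-algebraic of polynomial degree, and let $e\ge0$. There is a partition of $X$ into polynomially many effectively non-singular semi-algebraic sets $S$ of polynomial degree, with the following properties.
\begin{itemize}
\item[\rm(a)] The fibers $S_x$ are manifolds, and $E=TS_x\cap\ker\w_1\cap\cdots\cap\ker\w_\ell$ has constant dimension on $S$. Each $\Gamma\cap S_x$ is an analytic manifold with tangent spaces $E$. The differential of any coordinate vanishes on $E$ either at every point of $S$ or at none.
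\item[\rm(b)] For every $x$, and every polynomial $Q$ of degree at most $e$ (possibly zero), the set $\Gamma\cap S_x\cap\{Q=0\}$ has at most $C(n,\ell,e)$ connected components.
\item[\rm(c)] There is a semi-algebraic set $S^*\sub S$ of polynomial degree that meets every component of every $\Gamma\cap S_x$. It meets each component of positive dimension in a set of smaller dimension.
\end{itemize}
\end{theorem}

\begin{proof}
We use induction on $\dim X$. By (S), we may assume that $X$ is a cell. Forget the coordinates in which it is a section, and rescale the remaining fiber coordinates by a Nash diffeomorphism $\R\to(0,1)$. We obtain a Nash diffeomorphism $\varphi:\Omega\to X$ that carries fibers to fibers, with $\Omega$ open in $\R^{p'}\times(0,1)^d$. We use the same letter $x$ for corresponding base points.

Let $\eta_i=\sum_ka_{i,k}\,dz_k$ be the restriction of $\varphi^*\w_i$ to the fibers. After removing from $\Omega$ a closed nowhere dense set of polynomial degree, all the families $(\eta_1,\ldots,\eta_i)$ and $(\eta_1,\ldots,\eta_\ell,d_z\varphi_j)$ have constant rank. Call the index $i$ {\em active} if $\eta_i$ is independent of its predecessors. Let $k$ be the number of active indices.

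Apply Proposition~\ref{prop:cut} to the map $A$ formed by $\varphi$ and the coefficients of the $\eta_i$. The value of $B$ depends only on $(n,\ell,e)$ and is specified below. The sets $S=\varphi(U)$ cover $X$ up to a set of smaller dimension and polynomial degree, to which the induction hypothesis applies. It remains to check (a), (b) and (c) for $S=\varphi(U)$.

\medskip\noindent(a) Fix $x$. Let $h_i$ be the pull-back of $y_i-f_i$ to $U_x$, and let $L_i=\{h_1=\cdots=h_i=0\}$. Then $L_0=U_x$ and $\varphi(L_\ell)=\Gamma\cap S_x$. We show that $L_i$ is a closed submanifold of $U_x$, with tangent spaces $\ker\eta_1\cap\cdots\cap\ker\eta_i$.

At the points of $L_i$ we have $dh_i=\eta_i$. So if $i$ is active, $L_i$ is a regular hypersurface of $L_{i-1}$. If $i$ is not active, $\eta_i$ vanishes on $TL_{i-1}$. Then, along any compact smooth path in $L_{i-1}$, equation~\eqref{eq:chain} gives $|h_i'|\le{\rm const}\cdot|h_i|$. Hence $L_i$ is a union of components of $L_{i-1}$. Together with the constancy of the ranks, this proves (a).

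\medskip\noindent(b) Take $N$ points in distinct components of $L_\ell\cap\{Q\circ\varphi=0\}$. Choose $R$ such that $1/g<R-1$ at these points, and put $\psi=1/g+\kappa\,(Q\circ\varphi)^2$. As $\kappa\to+\infty$, the compact sets $L_\ell\cap\{\psi\le R\}$ decrease to a subset of $\{Q\circ\varphi=0\}$. So for large $\kappa$, our points lie in distinct components of $L_\ell\cap\{\psi\le R\}$.

For small $\lambda\in\R^d$, the minimum of $\psi+\lambda\cdot z$ on each of these components is attained where $\psi<R$, hence at a critical point on $L_\ell$. This gives $N$ solutions $(z,w)\in L_\ell\times\R^k$ of
\begin{equation}\label{eq:lagrange}
g^2\Bigl(\sum_{i\ \rm active}w_i\eta_i-d_z\psi-\lambda\cdot dz\Bigr)=0.
\end{equation}
The manifold $L_\ell\times\R^k$ has dimension $d$. By Sard's lemma, we can choose $\lambda$ so that all solutions are non-degenerate. The equations are $B_\ell$-functions of $(A,g)$, with $B_\ell$ bounded.

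Suppose that a square system $H$ of $B_i$-functions has $N$ non-degenerate zeros on $L_i\times\R^k$. If $i$ is not active, they are non-degenerate zeros on $L_{i-1}\times\R^k$ as well. If $i$ is active, apply Lemma~\ref{lem:rolle} to $M=L_{i-1}\times\R^k$, with
\[
h=h_i,\quad\w=\eta_i,\quad\rho=1/g+|w|^2,\quad t=0,\quad[a,b]=[-1,1].
\]
For $J$, take the determinant in the coordinates $(z,w)$ of the differentials of $H$ and of the active forms $\eta_j$ with $j\le i$. By Remark~\ref{rem:sard}, we obtain a square system with $N$ non-degenerate zeros on $L_{i-1}\times\R^k$. It consists of $B_{i-1}$-functions, where $B_{i-1}$ depends only on $B_i$, $n$ and $\ell$.

After $\ell$ steps we reach $U_x\times\R^k$. With $B=B_0$, Proposition~\ref{prop:cut} gives $N\le C$.

\medskip\noindent(c) Let $S^*$ be the set of points where $d(g\circ\varphi^{-1})$ vanishes on $E$. By properness, $g$ has a maximum on each component of $L_\ell$. If $g$ is constant on a component, that component is compact. This is impossible when $\dim E>0$, because some coordinate then has no critical point on it. So in that case the critical points of $g$ form a proper analytic subset of each component.
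\end{proof}

\begin{rem}[Algebraic case]
For $\ell=0$ and $p=0$, the theorem cuts a semi-algebraic set of degree $D$ into polynomially many pieces, each of which meets {\em every} real variety of bounded degree in a bounded number of components.
\end{rem}

We return to Definition~\ref{df:width}. Call a set {\bf controlled} if it has bounded width and polynomial degree. The following operations preserve controlled sets: unions of polynomially many sets, intersections and products of boundedly many sets, and projections.

The functions occurring in~\eqref{eq:Y} form a Pfaffian chain of bounded length in the variables $(x,u,z)$. From now on, $\Gamma$ is the graph of that chain. We include the conditions $u_i\in I^\nu$ in $X$, so that $Y=\pi(\Gamma\cap X)$ for a coordinate projection $\pi$. Both the next lemma and Section~4.1 hold in the restricted setting as well as in the general one.

\begin{lemma}[Fibers]\label{lem:fibers}
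Let $Y\sub\R^p\times\R$ be controlled, with coordinates $(x,t)$.
\begin{enumerate}
\item We can write $Y=\pi(\Gamma\cap X)$, with $X$ of polynomial degree, in such a way that $\pi$ has finite fibers on $\Gamma\cap X$.
\item $Y$ is a union of polynomially many controlled sets $\pi(\Gamma\cap S)$ of two types. For those of {\em open type}, the fibers over $\R^p$ are open in $\R$. For those of {\em finite type}, the fibers have bounded cardinality.
\end{enumerate}
\end{lemma}

\begin{proof}
For part~1, apply Theorem~\ref{th:part} over the base $(x,t)$, and replace $X$ by the union of the sets $S^*$. This preserves $Y$, and lowers the largest dimension of a fiber if it is positive. Repeat a bounded number of times.

For part~2, apply Theorem~\ref{th:part} over the base $x$. If $dt$ never vanishes on $E$, then $t$ is a submersion on $\Gamma\cap S_x$. Otherwise $t$ is constant on each component of $\Gamma\cap S_x$, and (b) applies.
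\end{proof}

We write $Y^{\rm op}$ and $Y^{\rm fin}$ for the unions of the sets of each type.

\section{Cell decomposition of restricted sets}

We first reduce Theorem~\ref{th:main} to the following property, and then establish that property for restricted sets.

\begin{quote}
{\bf (Bd)} For every controlled $Y\sub\R^p\times\R$, there is a controlled $Z\sub\R^p\times\R$ such that, for every $x$, the fiber $Z_x$ is finite and contains the boundary of $Y_x$ in $\R$.
\end{quote}

\subsection{From boundaries to cells}

\begin{proposition}\label{prop:cells}
In either setting, {\rm(Bd)} implies Theorem~\ref{th:main} and parts~1 and~2 of Corollary~\ref{cor:main}.
\end{proposition}

\begin{proof}
{\bf Step one:} {\em partitions.}
We show by induction on $n$ that polynomially many controlled sets $Y_h\sub\R^n$ admit a compatible partition of $\R^n$ into polynomially many controlled sets. The case $n=0$ is trivial.

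Let $Z$ be the union of $\R^{n-1}\times\{0\}$ and of the sets given by (Bd) for the $Y_h$. By Lemma~\ref{lem:fibers}, $Z$ is a union of polynomially many controlled sets $Z_j$, whose fibers have at most $C$ points, with $C$ bounded. For $1\le i\le k\le C$, the set
\[
Z_{j,k,i}=\{(x,t)\mid\exists\,t_1<\cdots<t_k\ \hbox{in}\ (Z_j)_x,\ t=t_i\}
\]
is controlled, {\em because $k$ is bounded}. Consider the projections of these sets to $\R^{n-1}$. For any two triples $\sigma,\sigma'$ of indices, any $h$ and any $\delta\in\{-1,0,1\}$, consider also
\begin{align*}
&\{x\mid\exists t\in(Z_\sigma)_x,\ \exists t'\in(Z_{\sigma'})_x,\ t<t'\},\\
&\{x\mid\exists t\in(Z_\sigma)_x,\ \exists t'\in(Z_{\sigma'})_x,\ (x,\tfrac12(t+t')+\delta)\in Y_h\}.
\end{align*}
Apply the induction hypothesis to all these subsets of $\R^{n-1}$, and let $P$ be one part of the partition.

Over $P$, each $(Z_j)_x$ has a constant cardinality $k_j$, and each $Z_{j,k_j,i}$ is the graph of a function. The order relations between these functions are constant. So the distinct ones can be listed as $\xi_1<\cdots<\xi_q$. Their graphs, and the bands between, below and above them, are controlled.

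A fiber of a band contains no boundary point of $(Y_h)_x$, so it lies inside or outside $(Y_h)_x$. The last family of sets above shows that the alternative does not depend on $x\in P$, and likewise for the graphs. This gives the required partition.

It follows that Boolean combinations of polynomially many controlled sets are controlled. The same is then true of every set obtained from them with a bounded number of quantifiers. This proves part~2 of the corollary.

\medskip\noindent{\bf Step two:} {\em continuity.}
We prove the theorem by induction on $n$. Let $\D_0$ be a cell decomposition of $\R^{n-1}$ compatible with the sets $P$. Given $\D_k$, consider its cells $P'$, and the sets of discontinuity of the restrictions $\xi_i|_{P'}$. These sets are controlled by Step one, and have smaller dimension than $P'$ by (O). Let $\D_{k+1}$ be compatible with all these cells and sets.

By induction on $k$, the $\xi_i$ are continuous on each cell of $\D_k$ of dimension at least $n-k$. So the graphs and bands over $\D_n$ form the required cell decomposition. Finally, complements and connected components are unions of cells.
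\end{proof}

\subsection{Boundaries of restricted sets}

\begin{proposition}\label{prop:bdr}
Property {\rm(Bd)} holds in the restricted setting.
\end{proposition}

\begin{proof}
We use induction on the dimension $d$ of the projection of $Y$ to $\R^p$. The case $Y=\varnothing$ is trivial. Write $Y=\pi(V)$, with $V=\Gamma\cap X$ as in part~1 of Lemma~\ref{lem:fibers}, so that $\dim V\le d+1$. Let $V_j=\Gamma\cap S_j$ be the pieces given by part~2.

By (G1), the set $Y'=\bigcup_j\pi(\partial V_j)$ is controlled, and its dimension is at most $d$. So the projection $P$ of $(Y')^{\rm op}$ to $\R^p$ is controlled, of dimension less than $d$. By induction, (Bd) holds for $Y\cap(P\times\R)$, with some set $Z'$. We take
\[
Z=Y^{\rm fin}\cup(Y')^{\rm fin}\cup Z'.
\]
Only the points $x\notin P$ need to be checked. Let $t_0$ be a boundary point of $Y_x$. Since $I^\nu$ is compact, we have $(x,t_0)=\pi(v)$ for some $j$ and some $v\in\overline{V_j}$. If $v\in V_j$, this piece is of finite type, because $t_0$ is not interior to $Y_x$. Otherwise $t_0$ lies in $Y'_x=(Y')^{\rm fin}_x$.
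\end{proof}

This proves Theorem~\ref{th:main} and Corollary~\ref{cor:main}, parts~1 and~2, in the restricted setting. The last assertion of the corollary follows as well. A set of $*$-format $F$ and $*$-degree $D$ is a union of projections of connected components of restricted semi-Pfaffian sets, whose formats are at most $F$ and whose degrees add up to at most $D$. Part~1 applies to each of these components, in its own chain. The opposite comparison is~\cite[Remark~10]{bv}.

\section{Cell decomposition of exponential sets}

It remains to prove (Bd) when the variables $z$ may tend to infinity. In this section, {\bf r-controlled} means controlled in the restricted setting, for the chain $(\f(u),e^{u_0})$ on $I^{\nu+1}$. Such sets are controlled in the general setting. By Section~4, they are stable under Boolean operations and under a bounded number of quantifiers.

We first show that r-controlled sets are governed at infinity by monomials of polynomial degree. For an integer vector $\mu$, we write $|\mu|=\max|\mu_i|$.

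\subsection{Bounds on exponents}

\begin{lemma}[Power functions]\label{lem:power}
If the graph of $s\mapsto s^q$ on $(0,1]$ is r-controlled, then $q$ is a rational number with polynomial numerator and denominator.
\end{lemma}

\begin{proof}
Taking reciprocals if necessary, we may assume that $q>0$. Let $(s,s')$ be the coordinates in the plane. By Lemma~\ref{lem:fibers}, the graph is the projection of a set $\Gamma\cap X$ of dimension one. Partition $X$ by Theorem~\ref{th:part}, with $p=0$. Some piece $\Gamma\cap S$ contains an analytic arc along which $s\to0$. This arc ends at a point $v\in\Gamma$, near which the chain is holomorphic.

The set $S$ is effectively non-singular, and $\dim E=1$. So among the equations of $S$, restricted to $\Gamma$, we can choose $F_1,\ldots,F_{N-1}$, with $N=\dim\Gamma$, such that $dF_1\wedge\cdots\wedge dF_{N-1}\wedge ds$ is not identically zero on the arc.

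The arc lies in an irreducible germ of complex curve at $v$, on which the $F_i$ vanish. Let $\kappa$ and $\kappa'$ be the orders of $s$ and $s'$ on its normalization, so that $q=\kappa'/\kappa$. For small $\e\ne0$, this curve carries $\kappa$ non-degenerate solutions of $F_1=\cdots=F_{N-1}=s-\e=0$. Hence $\kappa$ is polynomial, by (G2). The same argument applies to $\kappa'$.
\end{proof}

For $W\sub(0,\infty)^n$, let $\A(W)$ be the set of limits of sequences $\tau_i^{-1}\log w_i$, with $w_i\in W$ and $\tau_i\to+\infty$. This is the logarithmic limit set of Bergman~\cite{berg}; see~\cite{al} for the real case.

\begin{lemma}[Logarithmic limits]\label{lem:log}
Let $W\sub(0,\infty)^n$ be r-controlled, with empty interior. There is a polynomial bound $H$ such that every $a\in\A(W)$ satisfies $\mu\cdot a=0$ for some $\mu\in\Z^n$ with $0<|\mu|\le H$.
\end{lemma}

\begin{proof}
We use induction on $n$. For $n=1$, the set $W$ is finite and $\A(W)\sub\{0\}$. A set of dimension at most $n-2$ is handled by projecting it to $(0,\infty)^{n-1}$.

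Outside such a set, $W$ is a $C^1$ hypersurface. Split it according to which component of the normal vector is largest in logarithmic coordinates, and decompose each part into cells. Up to a permutation of the coordinates, we are reduced to the graph of an r-controlled $C^1$ function $h>0$ on an open cell $P\sub(0,\infty)^{n-1}$, such that the functions
\[
\lambda_i=\partial\log h/\partial\log w_i
\]
satisfy $|\lambda_i|\le1$.

Let $a=(a',a_n)\in\A(W)$. If $a'\in\A(\partial P\cap(0,\infty)^{n-1})$, we conclude by induction. Otherwise there are an open ball $\Delta$ around $a'$ and a number $\tau_0$ such that the connected set $\{e^{\tau b}\mid b\in\Delta,\ \tau\ge\tau_0\}$ avoids $\partial P$. This set meets $P$, so it lies in $P$. The functions
\[
\psi_\tau(b)=\tau^{-1}\log h(e^{\tau b}),\qquad b\in\Delta,
\]
form a definable family, and have bounded gradients $\lambda(e^{\tau b})$. As $\tau\to\infty$, they therefore converge to a Lipschitz function $\psi$, which is homogeneous of degree one and satisfies $\psi(a')=a_n$.

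By (O), applied with $\e=1/\tau$, the gradients converge locally uniformly on a dense open subset of $\Delta$. Let $b$ be in that subset, and let $q=\nabla\psi(b)$. We claim that each $q_i$ is as in Lemma~\ref{lem:power}.

For $w\in P$, let $w^{(\sigma)}$ be obtained by multiplying $w_i$ by $\sigma$. Consider the pairs $(s,s')\in(0,1]\times\R$ with the following property: for every $\delta>0$, there is $w\in P$ such that
\begin{align*}
&w^{(\sigma)}\in P\ \hbox{ and }\ |\lambda_i(w^{(\sigma)})-q_i|<\delta\quad\hbox{for all }\sigma\in[s,1],\\
&|h(w^{(s)})/h(w)-s'|<\delta.
\end{align*}
These pairs form an r-controlled set, since $q_i$ occurs only as a coefficient. Integrating $\lambda_i$ shows that each pair satisfies $s'=s^{q_i}$. Conversely, the choice $w=e^{\tau b}$, with $\tau$ large, shows that every pair $(s,s^{q_i})$ occurs. This proves the claim.

So $q$ belongs to a fixed finite set of rational vectors of polynomial height. Euler's identity gives $\psi(b)=q\cdot b$. Letting $b$ tend to $a'$, we find $a_n=q\cdot a'$ for one of these vectors $q$. It remains to clear denominators.
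\end{proof}

\begin{lemma}[Exceptional values]\label{lem:exc}
Let $V$ be an r-controlled set of dimension at most $k+1$. Let $t:V\to\R$ and $w:V\to(0,\infty)^{k+1}$ be r-controlled. Call $t_0\in\R$ {\em $H$-exceptional} if there is a sequence in $V$ along which $t\to t_0$ and
\[
|\mu\cdot\log w|\to\infty\quad\hbox{for all }\mu\in\Z^{k+1}\hbox{ with }0<|\mu|\le H.
\]
Then, for some polynomial $H$, there are only finitely many $H$-exceptional values.
\end{lemma}

\begin{proof}
For all but finitely many $t_1$, the set $W=w(V\cap\{t=t_1\})$ has dimension at most $k$. Lemma~\ref{lem:log} applies to these sets, with one and the same $H$. Let
\[
\chi(w)=\min_{0<|\mu|\le H}\max(w^\mu,w^{-\mu}).
\]
Then $\chi$ is bounded from above on each such $W$. Otherwise, there would be a subanalytic arc in $W$, with $w_i(r)\sim c_ir^{a_i}$ as $r\to+\infty$, along which $\chi\to\infty$. We would have $a\in\A(W)$ and $\mu\cdot a\ne0$ for all the $\mu$ considered, a contradiction.

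The supremum of $\chi\circ w$ on $V\cap\{t=t_1\}$ is thus a definable function of $t_1$, finite outside a finite set. By o-minimality it is locally bounded outside a finite set. That set contains every exceptional value.
\end{proof}

Being $H$-exceptional is a first-order condition: for every $R>0$, some point of $V$ satisfies $|t-t_0|<1/R$ and $\chi(w)>R$. So in an r-controlled family, the exceptional values form an r-controlled family.

\subsection{Boundaries of exponential sets}

\begin{proposition}\label{prop:bde}
Property {\rm(Bd)} holds in the general setting.
\end{proposition}

\begin{proof}
Let $v_i$ be the coordinate that stands for $e^{z_i}$. We may assume that $v_i>0$ on $X$. The Pfaffian form of $e^{z_i}$ is then a non-zero multiple of $\theta_i=dv_i/v_i-dz_i$.

Apply both parts of Lemma~\ref{lem:fibers}, and include $Y^{\rm fin}$ in $Z$. It remains to treat $Y=\pi(\Gamma\cap S)$, where $S$ is a piece of open type with $\dim E=1$.

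\medskip\noindent{\bf Step one:} {\em keeping only bounded exponentials.}
Let $T=(T_1,\ldots,T_j)$ be independent vectors in $\Z^m$, with $0\le j\le m$, and let $k=m-j$. Let $K\sub\{1,\ldots,m\}$ be a set of $k$ indices whose coordinate vectors complete $T$ to a basis of $\Q^m$. For $a\in\R^j$ and $b\in(0,\infty)^j$, let $V_T(x,a,b)$ be the set of points of $S_x$ that satisfy the equations of $\Gamma$ for $\f(u_1),\ldots,\f(u_m)$, and also
\[
0\le T_i\cdot z-a_i\le1,\qquad v^{T_i}=b_i\,e^{T_i\cdot z-a_i},\qquad1\le i\le j.
\]
When the $|T_i|$ are polynomial, this is an r-controlled family. The set $V_T(x,a,e^a)$ contains every point of $\Gamma\cap S_x$ that satisfies the displayed inequalities.

A vector tangent to a smooth stratum of $V_T(x,a,b)$ lies in $TS_x$. It is annihilated by the forms of $\f(u_1),\ldots,\f(u_m)$, and by each $T_i\cdot\theta$. The $k$ further conditions $\theta_i=0$, for $i\in K$, would put it in $E$. Therefore
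\[
\dim V_T(x,a,b)\le k+1.
\]

\medskip\noindent{\bf Step two:} {\em definition of $Z$.}
We choose polynomial bounds $H_1,\ldots,H_m\ge1$ in turn. Let $j<m$, and suppose that $H_1,\ldots,H_j$ are chosen. Take $T$ and $K$ as above with $|T_i|\le H_i$, and take $q\in\Z^K\bs\{0\}$. Apply Lemma~\ref{lem:exc} to
\[
V=V_T(x,a,b)\cap\{q\cdot z\ne0\},\qquad w=\bigl(|q\cdot z|,\ (v_i)_{i\in K}\bigr).
\]
The quantities $q,x,a,b$ occur only as coefficients. So a single polynomial value $H=H_{j+1}$ works for all these choices. Let $\Sigma_{T,K,q}(x,a,b)$ be the finite set of exceptional values.

For $j=m$, take for $T$ the standard basis. Let $\Sigma_\partial(x,a,b)$ be the set of values of $t$ on the frontier of $V_T(x,a,b)$. It is finite, since $\dim V_T(x,a,b)\le1$.

Let $\Sigma$ range over $\Sigma_\partial$ and over the $\Sigma_{T,K,q}$ with $|q|\le H_{j+1}$. These are polynomially many r-controlled families. So the set
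\[
Z=\bigcup_\Sigma\{(x,t)\mid\exists a,\ t\in\Sigma(x,a,e^a)\}
\]
is controlled. Every unit cube is covered by finitely many unit cubes with integer corners. Passing to subsequences, we see that the integer vectors $a$ already yield all the exceptional values. For $\Sigma_\partial$, every value comes from a point of $\overline{\Gamma\cap S_x}\bs S$, and again arises from an integer vector $a$. Hence $Z_x$ is countable, and so it is finite by (O).

\medskip\noindent{\bf Step three:} {\em every boundary point lies in $Z$.}
Let $t_0$ be a boundary point of the open set $Y_x$. Take a sequence in $\Gamma\cap S_x$ along which $t\to t_0$. After extraction, $q\cdot z$ converges in $[-\infty,+\infty]$ for every $q\in\Z^m$. Choose independent vectors $T_1,\ldots,T_j$, with $j$ as large as possible, such that $|T_i|\le H_i$ and each $T_i\cdot z$ has a finite limit.

If $j=m$, a subsequence converges to a point of $\Gamma$. This point is not in $S$, since $t_0\notin Y_x$. So $t_0\in\Sigma_\partial(x,a,e^a)$ for a suitable $a$.

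Now let $j<m$, choose $K$, and suppose that $t_0\notin Z_x$. The sequence eventually lies in one set $V_T(x,a,e^a)$. Let
\[
\Lambda=\{q\in\Z^K\mid0<|q|\le H_{j+1}\}.
\]
By the maximality of $j$, we have $|q\cdot z|\to\infty$ for all $q\in\Lambda$. Given $q\in\Lambda$, the value $t_0$ is not exceptional for $(T,K,q)$, and $\log v_i=z_i$ along our sequence. So there is a non-zero $(\mu_0,\mu)\in\Z\times\Z^K$, of norm at most $H_{j+1}$, such that
\[
\mu_0\log|q\cdot z|+\mu\cdot z=O(1)
\]
along a subsequence. Each of the two terms tends to infinity in absolute value when its coefficient is non-zero. Hence $\mu_0\ne0$ and $\mu\in\Lambda$, and it follows that $\mu\cdot z=o(|q\cdot z|)$.

Repeating this with $\mu$ in place of $q$, we obtain $q_0,\ldots,q_k\in\Lambda$ and a subsequence along which $q_{i+1}\cdot z=o(|q_i\cdot z|)$ for all $i$. These $k+1$ vectors are then linearly independent. This is impossible in $\Z^K$, which has rank $k$.
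\end{proof}

Propositions~\ref{prop:cells} and~\ref{prop:bde} complete the proof of Theorem~\ref{th:main} and Corollary~\ref{cor:main}.

\end{document}
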